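# The time constant of high-dimensional first-passage percolation for arbitrary passage times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^d$, $d\ge 11$, with i.i.d. passage times of arbitrary law $F$ on $[0,+\infty]$. Let $\hat F$ be the Laplace transform of $F$, define $\theta_F$ by $\hat F(\theta_F)=p_c$, and set $\delta_F=p_c-\hat F(2\theta_F)$. We prove that the time constant is of order $\sqrt{\delta_F}/\theta_F$ and that geodesics use of order $1/\sqrt{\delta_F}$ edges per unit distance. The implicit constants depend only on $d$. For a large class of near-critical laws and large $d$, we also find the exact first-order behavior of the time constant, and show that the limit shape becomes a Euclidean ball.

## 1 Introduction and main results

**Background.** Hammersley and Welsh [16] introduced first-passage percolation as a model of propagation in a random medium; see [3, 19] for surveys. The speed of propagation is described by the time constant. Its existence follows from subadditivity, which does not say how it depends on the law of the passage times. This dependence is our subject.

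**First-passage percolation on $\mathbb Z^d$.** Let $(\omega_e)$ be i.i.d. variables of law $F$ on $[0,+\infty]$, indexed by the nearest-neighbor edges. The time $\omega(\pi)$ of a path is the sum of the $\omega_e$ along it, and $T(x,y)$ is the infimum of the times of the paths from $x$ to $y$. Let $p_c$ be the critical parameter of bond percolation. We call $F$ *admissible* if
$$F(\{0\})<p_c<F([0,+\infty)).$$
For such $F$, Cerf and Théret [9] proved the existence of a norm $\mu_F$, the *time constant*, invariant under the lattice symmetries and with the following property. For $z\in\mathbb Z^d$, the ratio $T(0,nz)/n$ converges in law to a variable equal to $\mu_F(z)$ with probability $\vartheta^2$ and to $+\infty$ otherwise. Here $\vartheta>0$ is the density of the infinite cluster of edges with finite time. The unit ball of $\mu_F$ is the *limit shape*.

**Properties of $F\mapsto\mu_F$.** The time constant has been estimated for particular families of laws.

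- For Bernoulli times, Basdevant, Gouéré and Théret [5] found its first-order behavior as the density of zeros tends to $0$.
- As this density tends to $p_c$ in the plane, Chayes, Chayes and Durrett [11] showed that it vanishes like the inverse correlation length.
- For a fixed law and $d\to\infty$, see [4, 19].
- The closest result to ours is due to Gu, Hutchcroft and Li [15, Theorem 1.3]. They found, in high dimensions, the order of the time constant of the chemical distance as $p\downarrow p_c$.

In last-passage percolation, the problem of determining the shape function up to constants is treated in [6]. To our knowledge, no estimate of this kind, uniform over all laws, was known for first-passage percolation. The difficulty lies in the laws for which the useful edges barely percolate.

**Main results.** Write $\hat F(\theta)=\int_{[0,\infty)}e^{-\theta t}F(dt)$. For admissible $F$, define $\theta_F>0$ and $\delta_F\in(0,p_c)$ by
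$$\hat F(\theta_F)=p_c,\qquad \delta_F=p_c-\hat F(2\theta_F).$$
We write $|\cdot|$ for the Euclidean norm.

**Theorem 1.** *Let $d\ge11$. There are $c,C>0$, depending only on $d$, such that for every admissible $F$ and every $z\in\mathbb R^d$,*
$$c\,\frac{\sqrt{\delta_F}}{\theta_F}\,|z|\ \le\ \mu_F(z)\ \le\ C\,\frac{\sqrt{\delta_F}}{\theta_F}\,|z|.$$

**Theorem 2.** *Let $d\ge 11$. There are $c,C>0$, depending only on $d$, such that the following holds for every admissible $F$ and $z\in\mathbb Z^d\setminus\{0\}$. Almost surely, for all large $n$, every self-avoiding path from $0$ to $nz$ with time at most $2n\mu_F(z)$ has between $c\,n|z|/\sqrt{\delta_F}$ and $C\,n|z|/\sqrt{\delta_F}$ edges.*

In particular, these bounds hold for all geodesics, with probability tending to one given $T(0,nz)<\infty$. The table gives the resulting orders of magnitude in four examples, with $U$ uniform on $[0,1]$.

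| Passage time | Regime | $\mu_F(e_1)$ | Edges per unit distance |
|---|---|---|---|
| $0$ with probability $p$, else $U^{1/\alpha}$ | $p\uparrow p_c$ | $(p_c-p)^{1/2+1/\alpha}$ | $(p_c-p)^{-1/2}$ |
| $e^{\beta U}$ (strong disorder) | $\beta\to\infty$ | $\beta^{-1/2}e^{\beta p_c}$ | $\beta^{1/2}$ |
| $0$ with probability $p$, else $1$ | $p\uparrow p_c$ | $(p_c-p)^{1/2}/\log\frac1{p_c-p}$ | $(p_c-p)^{-1/2}$ |
| $1$ with probability $p$, else $+\infty$ | $p\downarrow p_c$ | $(p-p_c)^{-1/2}$ | $(p-p_c)^{-1/2}$ |

The last line is the case treated in [15].

**First-order behavior near criticality.** Let $\tau_p(x)$ be the probability that $0$ and $x$ are connected in bond percolation. Our third theorem uses two finer estimates on $\tau_p$. For $d\ge15$, Liu and Slade [21] proved that
$$\tau_p(x)\asymp \frac{\max\{1,m(p)|x|_p\}^{(d-3)/2}}{|x|_p^{d-2}}\;e^{-m(p)|x|_p},\tag{1}$$
uniformly in $p<p_c$ close to $p_c$ and in large $x$. Here $m(p)$ is the inverse correlation length, and $|\cdot|_p$ is a norm which tends to $|\cdot|$ as $p\uparrow p_c$. In high dimensions, Hara [17] (see also [18, Section 1.3]) proved that for some $A=A(d)>0$,
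$$m(p)\sim A\sqrt{p_c-p}\qquad(p\uparrow p_c).\tag{2}$$

**Theorem 3.** *Let $d\geq 15$ be large enough for (2) to hold. Let $(F_n)$ be laws on $[0,+\infty]$, and let $\theta_n>0$ and $\delta_n>0$ with $\delta_n\to0$. Assume that for every $\theta>0$,*
$$\frac{p_c-\hat F_n(\theta\theta_n)}{\delta_n}\longrightarrow\psi(\theta)\in\mathbb R,$$
*that $\psi$ takes both signs, and that $\psi(\theta)=o(\theta)$ as $\theta\to\infty$. Then, uniformly in $z\ne0$,*
$$\mu_{F_n}(z)\sim A\,|z|\,\frac{\sqrt{\delta_n}}{\theta_n}\,\max_{\theta:\,\psi(\theta)>0}\frac{\sqrt{\psi(\theta)}}{\theta}.$$
*In particular, the rescaled limit shape converges to a Euclidean ball.*

For example, if $\omega_e$ is $0$ with probability $p$ and exponential of mean one otherwise, then $\psi(\theta)=1-1/\theta$ and
$$\mu(z)\sim\frac{2A}{3\sqrt3\,(1-p_c)}\,(p_c-p)^{3/2}\,|z|\qquad(p\uparrow p_c).$$
If $\omega_e=e^{\beta U}$, then $\psi(\theta)=\log\theta+\gamma_E$, with $\gamma_E$ Euler's constant, and
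$$\mu(z)\sim A\,e^{\gamma_E-1/2}\,(2\beta)^{-1/2}\,e^{\beta p_c}\,|z|\qquad(\beta\to\infty).$$

Theorem 3 does not cover the last two lines of the table. We prove nothing in low dimensions, and by [11] the formula of Theorem 1 fails in the plane. Apart from two quoted percolation estimates, the proofs of Theorems 1 and 2 use only $d>6$.

**Strategy of the proof and organization of the paper.** Keeping each edge with probability $e^{-\theta\omega_e}$ produces a percolation of parameter $\hat F(\theta)$. This gives a lower bound on $\mu_F$, analogous to the first-moment bound for branching random walks [8].

For the upper bound, we explore a sparse population of reached vertices, renew it at each correlation length, and compare it with oriented percolation. Proposition 6 shows that the population survives as soon as its expected size grows. The comparison follows the dynamic renormalization of [14], and the separation of a vertex from its offspring adapts a device of [1]. Like the scheme of [15], ours works at the scale of the correlation length and does not use local uniqueness.

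Theorems 1 and 2 are proved in Section 2, and Theorem 3 in Section 3. Two standard lemmas are proved in the Appendix.

## 2 Proof of Theorems 1 and 2: arbitrary laws

### 2.1 Setting and notations

Let $\|\cdot\|$ be the sup norm and $\Lambda_n=\{x\in\mathbb Z^d:\|x\|\le n\}$. Set $\langle x\rangle=\max(1,\|x\|)$, $g(x)=\langle x\rangle^{2-d}$ and $\chi(p)=\sum_x\tau_p(x)$. Since $d>6$,
$$g^{*2}(x)\le C\langle x\rangle^{4-d},\qquad g^{*3}(x)\le C\langle x\rangle^{6-d}.$$
We use two results, both valid for $d\ge11$.

**(P1)** [18, Theorems 1.1 and 1.2]. For $p\le p_c$,
$$\tau_p(x)\le Cg(x)e^{-c\sqrt{p_c-p}\,\|x\|},\qquad\text{hence}\qquad \chi(p)\le \frac{C}{p_c-p}.$$
If also $p\ge p_c/2$, then $\mathbb P_p(0\leftrightarrow\partial\Lambda_n)\le Cn^{-2}e^{-c\sqrt{p_c-p}\,n}$.

**(P2)** [10, Theorem 2]. At $p_c$, two distinct points $x,y\in\Lambda_n$ are connected inside $\Lambda_{2n}$ with probability at least $c\,g(x-y)$.

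We also use the BK inequality for general product measures [2, 7]. It extends the tree-graph bounds of [1] to passage times, as follows. Fix $t$ and set $k(x)=\mathbb P(T(0,x)\le t)$. Let $Q(\cdot)$ be the probability that the listed points lie in one connected subgraph of total time at most $t$. Such a subgraph contains a tree joining the points, whose branches are disjoint paths of time at most $t$. Therefore
$$\begin{aligned}
\sum_{y,y'}Q(v,y,y')&\le\|k\|_1^3,\qquad\qquad \sum_yQ(v,v',y)\le\|k\|_1\,k^{*2}(v-v'),\\
\sum_{y,y'}Q(v,v',y,y')&\le\|k\|_1^3\,k^{*2}(v-v')+2\|k\|_1^2\,k^{*3}(v-v').
\end{aligned}\tag{3}$$

### 2.2 A related percolation model

Fix $\theta>0$. Given the passage times, declare each edge $e$ *open* with probability $e^{-\theta\omega_e}$, independently. The open edges form a percolation of parameter $\hat F(\theta)$.

**Lemma 4.** *For any set $\Pi$ of self-avoiding paths and any $t\ge0$,*
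$$\mathbb P(\exists\pi\in\Pi:\ \omega(\pi)\le t)\le e^{\theta t}\,\mathbb P_{\hat F(\theta)}(\text{some }\pi\in\Pi\text{ is open}).$$

*Proof.* Given the times, select such a path if there is one. It is open with probability at least $e^{-\theta t}$. ∎

**Lemma 5.** *For $p<p_c$, the probability that there is an open self-avoiding path with $N$ edges starting at $0$ is at most $\exp(-\lfloor N/(e\chi(p))\rfloor)$.*

Lemma 5 is proved in the Appendix. Suppose $F(\{0\})<p_c$. The two lemmas show that almost surely, for each $t$, only finitely many self-avoiding paths from $0$ have time at most $t$. Hence geodesics exist whenever $T(0,x)<\infty$, and
$$\mathbb P(T(0,x)\le t)\le e^{\theta t}\,\tau_{\hat F(\theta)}(x).\tag{4}$$

### 2.3 A related oriented model

Let $F^\flat$ be a measure on $[0,\infty)$ with $F^\flat\le F$. *Base times* $\omega^\flat_e$ are i.i.d. with law $F^\flat$, the missing mass being put at $+\infty$. We write $T^\flat$ for the associated passage time, and $T^\flat_n$ for its restriction to paths in $\Lambda_n$.

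Fix linearly independent vectors $\mathbf f_1,\mathbf f_2\in4\mathbb Z^d$, an integer $H\ge2$ and a number $C_0\ge1$.

**Proposition 6.** *There are an integer $R\ge1$ and a number $\kappa\in(0,1)$, depending only on $d,\mathbf f_1,\mathbf f_2,H,C_0$, with the following property. For every $D\ge1$ there is $r_0$ such that the statement below holds for all integers $r\ge r_0$.*

*Let $F$ be admissible, $F^\flat\le F$, $t_0,t_*\ge0$ and $\Gamma\in[1/D,D]$. Put*
$$\rho=r^{0.9},\qquad t_1=t_*+Rt_0,\qquad k(x)=\mathbb P(T^\flat(0,x)\le2t_1).$$
*Assume that:*

1. $F^\flat([0,t_0])\ge p_c/4$;
2. $k\le Dg$ *everywhere,* $\|k\|_1\le Dr^2$*, and* $k\le C_0g$ *on* $\Lambda_{3\rho}$;
3. *for $v\in\Lambda_{3r/2}$ and both boxes $B'=r(\mathbf f_1\pm\mathbf f_2)+\Lambda_r$, the sum $Z(v)=\sum_{y\in B'}\mathbb P(T^\flat_{Hr}(v,y)\le t_*)$ satisfies*
$$Z(v)\ge\Gamma r^2\qquad\text{and}\qquad \sum_{y\in B'}\mathbb P(T^\flat(v,y)\le t_*)\le C_0Z(v).$$

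*Let $(N_j)_{j\ge0}$ be integers in $[r^{4.1},r^{4.2}]$, and let $(s_j)_{j\ge0}$ be non-negative numbers such that*
$$(F-F^\flat)([0,s_j])\ge\sigma_j:=\frac{N_{j+1}}{\kappa\Gamma r^2N_j}.$$
*Then*
$$r\,\mu_F(\mathbf f_1)\le t_1+\limsup_{n\to\infty}\frac1n\sum_{j<n}s_j.$$

Here $N_j$ is the size of the population at step $j$. It is renewed through edges of time at most $s_j$, taken from the part of $F$ that the base model does not use. The proof is postponed to Section 2.6.

The next lemma, proved in the Appendix, will be used to check Item 3.

**Lemma 7.** *There are $c_0\in(0,1)$ and $C_1$, depending only on $d$, such that the following holds. Let $0<\delta\le p_c/4$, $r=\lfloor\delta^{-1/2}\rfloor$ and $K>0$. Suppose that $F^\flat$ has mass in $[p_c-2\delta,p_c]$ and that $\int t\,F^\flat(dt)\le K\delta$. If $r\le\|y-v\|\le7r$, then with probability at least $c_0r^{2-d}$ there is a path from $v$ to $y$ in $v+\Lambda_{14r}$ with base time at most $C_1K$.*

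### 2.4 Proof of Theorem 1

By convexity and symmetry, $\mu_F(e_1)\|z\|\le\mu_F(z)\le\mu_F(e_1)\|z\|_1$. It is therefore enough to treat $z=e_1$. The lower bound follows from (4) with $\theta=2\theta_F$ and (P1).

*Choice of the time scale.* The function $\delta(\theta)=p_c-\hat F(\theta)$ is increasing and concave, and it vanishes at $\theta_F$. Thus $\delta(\theta)\le\delta_F$ on $[\theta_F,2\theta_F]$, and $\delta(\theta)\le\delta_F\theta/\theta_F$ beyond. It follows that
$$\frac{\sqrt{\delta(\theta)}}\theta\le\frac{\sqrt{\delta_F}}{\theta_F}\qquad(\theta\ge\theta_F).\tag{5}$$

Let $K$ be a large constant depending only on $d$. The ratio $\theta\delta'(\theta)/\delta(\theta)$ tends to $+\infty$ as $\theta\downarrow\theta_F$ and to $0$ as $\theta\to\infty$. Choose $\theta$ at which it equals $K$. After rescaling the times we may assume $\theta=1$. Write $\delta=\delta(1)$. By (5), it suffices to prove $\mu_F(e_1)\le C\sqrt\delta$.

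*Splitting the law.* Let $\nu(dt)=e^{-t}F(dt)$. This measure has mass $p_c-\delta$, and $\int t\,\nu(dt)=K\delta\le1/e$. Thus $\delta\le1/K$, and $r=\lfloor\delta^{-1/2}\rfloor$ is large when $K$ is large. We may assume $r^{-2}\le2\delta$.

Set $F^\flat=(1-\delta)\nu$ and $t_0=4/p_c$. By Markov's inequality $\nu([0,t_0])\ge p_c/2$. This gives Item 1, and also
$$(F-F^\flat)([0,t_0])\ge p_c\delta/2.\tag{6}$$
Since $t\le2\sinh(t/2)$, we have $te^{-t}\le(1-e^{-t})e^{-t/2}$. Hence
$$K\delta\le\sum_{s\ge1}e^{-(s-1)/2}\int_{[0,s]}(1-e^{-t})\,F(dt).$$
As $\sum_{s\ge1}e^{-(s-1)/2}e^{s/4}<6$, there is an integer $s\ge1$ with
$$(F-F^\flat)([0,s])\ge\int_{[0,s]}(1-e^{-t})\,F(dt)\ge\tfrac16K\delta e^{s/4}.\tag{7}$$
In particular $e^{s/4}\le1/\delta\le2r^2$.

*Items 2 and 3.* Take $\mathbf f_1=4e_1$, $\mathbf f_2=4e_2$, $H=20$, $t_*=C_1K$ and $\Gamma=c_0$. The mass $q$ of $F^\flat$ lies in $[p_c-2\delta,p_c-\delta]$, and $k\le\tau_q$. By (P1) and Lemma 7, Items 2 and 3 hold with $C_0$ and $D$ depending only on $d$. In particular $R$, $\kappa$ and $r_0$ do not depend on $K$.

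*The population sizes.* By (6), edges of time at most $t_0$ limit the decay of the population to a constant factor per step. By (7), one step with edges of time at most $s$ makes up for of order $s$ such steps. Precisely, put
$$m=\Big\lceil\frac4{\kappa c_0p_c}\Big\rceil,\qquad J=\Big\lceil\frac s{100\log m}\Big\rceil,\qquad N_j=\lceil r^{4.1}\rceil\,m^{J-1-(j\bmod J)}.$$
Then $m^{J-1}\le e^{s/100}\le(2r^2)^{1/25}$, so $N_j\le r^{4.2}$ when $K$ is large.

- If $j\not\equiv J-1\pmod J$, then $\sigma_j\le p_c/(4r^2)\le p_c\delta/2$. By (6) we may take $s_j=t_0$.
- If $j\equiv J-1\pmod J$, then $\sigma_j\le2\delta e^{s/100}/(\kappa c_0)$. By (7) we may take $s_j=s$, provided $K\ge12/(\kappa c_0)$.

Proposition 6 now gives
$$4r\,\mu_F(e_1)\le C_1K+(R+1)t_0+100\log m.$$
The right side depends only on $d$, so $\mu_F(e_1)\le C\sqrt\delta$. ∎

### 2.5 Proof of Theorem 2

Put $\theta=2\theta_F$, $\delta=\delta_F$, $q=p_c-\delta$, $L=n\|z\|$ and $t=2n\mu_F(z)$. By Theorem 1, $\theta t\le C_2\sqrt\delta\,L$.

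By Lemmas 4 and 5 and (P1), the probability that some self-avoiding path from $0$ has at least $N$ edges and time at most $t$ is bounded by
$$\exp\big(C_2\sqrt\delta\,L-c\delta N+1\big).$$
For $N=\lceil C_3L/\sqrt\delta\rceil$ with $C_3$ large, this is summable in $n$.

For the lower bound, also delete each open edge with probability $b\le1/2$. The parameter becomes $(1-b)q\le p_c-bp_c$. So the probability that some self-avoiding path from $0$ to $nz$ has at most $N$ edges and time at most $t$ is bounded by
$$e^{\theta t}(1-b)^{-N}\tau_{(1-b)q}(nz)\le C\exp\big(C_2\sqrt\delta\,L+2bN-c\sqrt b\,L\big).$$
Take $b=K\delta$ with $K$ large, and then $N=\varepsilon L/\sqrt\delta$ with $\varepsilon$ small. The bound is again summable. If $K\delta>1/2$, the trivial bound of $L$ edges suffices. The Borel–Cantelli lemma concludes the proof. ∎

### 2.6 Proof of Proposition 6

In this section $C$ depends only on $d,\mathbf f_1,\mathbf f_2,H,C_0$. Constants $C'$, and terms $o(\cdot)$ as $r\to\infty$, may also depend on $R$ and $D$. Set
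$$\eta=\frac1{8C_0^2},\qquad w=Re_1,\qquad V=\lfloor r^{4.3}\rfloor,\qquad\kappa=\frac{(p_c/4)^R}{4(R+1)}.$$
The assumptions on $N_j$ and $\Gamma$ give
$$\sigma_j\le C'r^{-1.9},\qquad r^{2.1}/C'\le\sigma_jN_j\le C'r^{2.2}.\tag{8}$$

Let $(\omega^\sharp_e)$ be i.i.d. and independent of the base times, with law $F-F^\flat$ on $[0,\infty)$ and the missing mass at $+\infty$. Since $\mathbb P(\min(\omega_e^\flat,\omega_e^\sharp)\le t)\le F([0,t])$, we may assume $\omega_e\le\min(\omega_e^\flat,\omega_e^\sharp)$.

**The exploration.** A *site* is a pair $(j,i)$ with $j\ge0$, $|i|\le j$ and $i\equiv j\pmod 2$. It carries two boxes,
$$B_{j,i}=r(j\mathbf f_1+i\mathbf f_2)+\Lambda_r,\qquad\hat B_{j,i}=r(j\mathbf f_1+i\mathbf f_2)+\Lambda_{Hr}.$$
Distinct boxes $B_{j,i}$ are at distance at least $2r$. The *load* of a vertex $y$ relative to a set $S$ is
$$\mathcal L_S(y)=\sum_{b\in S\cap(y+\Lambda_\rho)}g(y+w-b).$$

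We construct finite sets $S_0\subset S_1\subset\cdots$. The site $(j,i)$ is *good* if $S_j\cap B_{j,i}$ contains $N_j$ vertices whose first coordinates are congruent modulo $R+1$ and whose loads relative to $S_j$ are at most $\eta$. In that case, let $U_{j,i}$ be such a set, chosen by a fixed rule.

Let $\lambda\in[r^{1/3},2r^{1/3}]$ be a multiple of $R+1$. The set $B_{0,0}\cap\lambda\mathbb Z^d$ has at least $cr^{14/3}$ points. Let $S_0$ consist of $N_0$ of them. Their loads are at most $R^{2-d}+C\lambda^{-d}\rho^2$, so $(0,0)$ is good when $R$ and $r$ are large.

Suppose $S_j$ is constructed and $(j,i)$ is good. The segments $[u,u+w]$, for $u\in U_{j,i}$, are pairwise disjoint. Moreover $u+w\notin S_j$, because $\eta<1$. On the segment from $u$ to $u+w$, let $e_u$ be the edge leaving the last vertex of $S_j$, and let $v_u$ be its other endpoint. The segment $\Sigma_u=[v_u,u+w]$ is the *stem* of $u$.

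The variables $\omega^\sharp_{e_u}$ have not been examined before, since different sites use different edges. With extra independent coins, we can therefore declare the vertices $u$ *active* independently with probability $\sigma_j$, in such a way that $\omega^\sharp_{e_u}\le s_j$ whenever $u$ is active.

From the vertices $v_u$ with $u$ active, run Dijkstra's algorithm for the base times in $\hat B_{j,i}\setminus S_j$. Stop at time $t_1$, or earlier if $V$ vertices have been reached. Call $\mathcal N_{j,i}$ the set of reached vertices, and put
$$S_{j+1}=S_j\cup\bigcup_{i:\ (j,i)\text{ good}}\mathcal N_{j,i}.$$

Let $\mathcal F_j$ be the information revealed in constructing $S_j$. The construction has three properties.

(a) Given $\mathcal F_j$, the base times of the edges not touching $S_j$ are i.i.d. with their original law.

(b) Any translate of $\Lambda_{Hr}$ contains at most $CV$ points of $S_j$.

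(c) Every vertex of $S_j$ is joined to $S_0$ by a path of time at most $\sum_{l<j}(t_1+s_l)$.

**Lemma 8.** *Let $\varepsilon_0>0$. If $R$ is large enough, independently of $D$, and $r$ is then large enough, the following holds. Given $\mathcal F_j$, if $(j,i)$ is good, then each of the sites $(j+1,i\pm1)$ is good with probability at least $1-\varepsilon_0$.*

*Proof of Proposition 6 using Lemma 8.* Given $\mathcal F_j$, the goodness of $(j+1,i)$ depends only on the activations and base times within distance $Cr$ of $B_{j+1,i}$. These events thus have a range of dependence in $i$ which does not depend on $R$, $D$ or $r$.

Apply the domination theorem of [20] at each level, with $\varepsilon_0$ small. It shows that the good sites stochastically dominate the cluster of $(0,0)$ in an oriented site percolation whose parameter is as close to $1$ as we wish. In such a percolation, the probability of reaching $(2n,0)$ is bounded below uniformly in $n$ [13].

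By (c), with probability bounded below, $B_{0,0}$ and $B_{2n,0}$ are therefore joined in time at most $\sum_{l<2n}(t_1+s_l)$. By Harris' inequality, we may also require all edges of these two boxes to have time at most $t_0$. Hence
$$\liminf_{n\to\infty}\ \mathbb P\Big(T(0,2nr\mathbf f_1)\le 2drt_0+\sum_{l<2n}(t_1+s_l)\Big)>0.$$
The convergence in law of $T(0,nz)/n$ gives the conclusion. ∎

*Proof of Lemma 8.* We work given $\mathcal F_j$, and translate so that $B_{j,i}=\Lambda_r$. Write $S$, $U$, $N$, $\sigma$ for $S_j$, $U_{j,i}$, $N_j$, $\sigma_j$, and $B'$ for the target box. Set $k_*(x)=\mathbb P(T^\flat(0,x)\le t_*)$, so that $k_*\le k$.

**Step 1: three estimates.** First, let $Y=\{y\in B':\mathcal L_S(y)\le\eta/2\}$. By (b), $\sum_{y\in B'}\mathcal L_S(y)\le CV\rho^2=o(r^d)$. Therefore
$$|B'\setminus Y|=o(r^d).\tag{9}$$

Second, the layer $(B'+\Lambda_{2\rho})\setminus B'$ has $o(r^d)$ points, all at distance at least $r$ from $\Lambda_{3r/2}$. Items 2 and 3 then give, for $v\in\Lambda_{3r/2}$,
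$$\sum_{y\in B'+\Lambda_{2\rho}}k_*(y-v)\le2C_0Z(v).\tag{10}$$

Third, for $u\in U$,
$$\sum_{u'\in U}\langle v_u-v_{u'}\rangle^{4-d}\le C'\big(\rho^2\mathcal L_S(u)+N\rho^{4-d}\big)\le C'r^{1.8}.\tag{11}$$
Here we separated the vertices $u'\in u+\Lambda_\rho$ from the others.

**Step 2: first moment.** For $u\in U$, let $\omega^u$ be the base configuration in which the times on $\Sigma_u$ are replaced by independent copies. For $y\in Y$, let $E_{u,y}$ be the intersection of three independent events:

- $u$ is active;
- every edge of $\Sigma_u$ has base time at most $t_0$, an event of probability $\pi_u\ge(p_c/4)^R$;
- the event $G_{u,y}$ that, in $\omega^u$, some path from $u+w$ to $y$ in $\Lambda_{Hr}\setminus S$ has time at most $t_*$.

On $E_{u,y}$, let $\mathcal G_{u,y}$ be the union of $\Sigma_u$ and such a path. It is a connected subgraph of $\Lambda_{Hr}\setminus S$, it contains $v_u$ and $y$, and its total base time is at most $t_1$. So $y\in S_{j+1}$, unless the exploration of $\mathcal N_{j,i}$ is stopped at $V$ vertices. By (8), this has probability at most $\sigma N\|k\|_1/V=o(1)$.

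Put $v=u+w$. In an i.i.d. configuration, a path counted in $Z(v)$ either avoids $S$ or splits at a point of $S$. By (a), (9) and BK,
$$\sum_{y\in Y}\mathbb P(G_{u,y})\ge Z(v)-o(r^2)-\sum_{b\in S\cap\Lambda_{Hr}}k(b-v)\sum_{y\in B'}k_*(y-b).$$
By Item 2 and (10), the points $b\in u+\Lambda_\rho$ contribute at most $2C_0^2\eta Z(v)=Z(v)/4$. By (b), the other points contribute at most $C'V\rho^{2-d}r^2=o(r^2)$.

Define
$$X=\sum_{u\in U,\,y\in Y}\mathbf 1_{E_{u,y}},\qquad\mathcal M=\sigma\sum_{u\in U}\pi_uZ(u+w).$$
We have shown that
$$\mathbb EX\ge\mathcal M/2,\qquad\mathcal M\ge(p_c/4)^R\,\sigma N\Gamma r^2.\tag{12}$$

**Step 3: variance and repetitions.** Let $u\ne u'$. If $\mathcal G_{u,y}$ and $\mathcal G_{u',y'}$ are disjoint, then $E_{u,y}$ and $E_{u',y'}$ occur disjointly. Otherwise $v_u,v_{u'},y,y'$ lie in a connected subgraph of total base time at most $2t_1$. By BK, (3), (11) and (8),
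$$\operatorname{Var}X\le C'\sigma Nr^6+C'\sigma^2r^6\sum_{u,u'\in U}\langle v_u-v_{u'}\rangle^{4-d}\le C'\sigma Nr^6=o(\mathcal M^2).$$
Let $X_2$ count the triples $(u,u',y)$ with $u\ne u'$ for which $E_{u,y}$ and $E_{u',y}$ both hold. The same estimates give
$$\mathbb EX_2\le C'\sigma^2r^2Nr^{1.8}=o(\mathcal M).$$

**Step 4: the new load.** Let $\mathcal L'=\mathcal L_{S_{j+1}\setminus S}$. We claim that, for $u\in U$ and $v=u+w$,
$$\sum_{y\in Y}\mathbb E\big[\mathbf 1_{E_{u,y}}\mathcal L'(y)\big]\le\sigma\pi_uZ(v)\big(CR^{6-d}+o(1)\big).\tag{13}$$

Let $U^*$ be the union of the sets $U_{j,i'}$ for which $\hat B_{j,i'}$ meets $B'+\Lambda_\rho$. It has at most $CN$ points. Suppose $E_{u,y}$ holds, and let $\gamma$ be a self-avoiding path realizing $G_{u,y}$. Take $b\in(S_{j+1}\setminus S)\cap(y+\Lambda_\rho)$. For some active $u'\in U^*$, there is a path from $v_{u'}$ to $b$ which avoids $S$ and has base time at most $t_1$.

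Keep the part of this path after its last visit to $\gamma\cup\Sigma_u$, or all of it if there is no such visit. Call $x$ its starting point. This part shares no edge with $\gamma$ or $\Sigma_u$, so it has the same time in $\omega^u$. One of the following therefore occurs in $\omega^u$.

($\alpha$) There are disjoint paths from $v$ to $x$, from $x$ to $y$ and from $x$ to $b$. The first has time at most $t_*$, and the others at most $t_1$.

($\beta$) There are disjoint paths of time at most $t_1$ from $v$ to $y$ and from $x$ to $b$. Here either $x\in\Sigma_u$, or $x=v_{u'}$ for an active $u'\in U^*\setminus\{u\}$.

These events are independent of the activity of $u$ and of the true base times on $\Sigma_u$. This accounts for the factor $\sigma\pi_u$ in (13).

By BK, case ($\alpha$) contributes at most
$$\sum_{y\in B'}\ \sum_x\ \sum_{b\in y+\Lambda_\rho}k_*(x-v)\,k(y-x)\,k(b-x)\,g(y+w-b).$$
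By Item 2 and (10), the terms with $\|x-y\|\le\rho$ sum to at most $2C_0^3Z(v)g^{*3}(w)\le CR^{6-d}Z(v)$. The other terms sum to at most $C'r^2\rho^{6-d}=o(r^2)$.

In case ($\beta$) we have $\|y+w-x\|\ge r$. By (8), its contribution is at most
$$C'r^2\,(R+1+\sigma N)\,r^{4-d}=o(r^2).$$
Since $Z(v)\ge r^2/D$, this proves (13).

**Step 5: conclusion.** Let $X_3$ count the pairs $(u,y)$ for which $E_{u,y}$ holds and $\mathcal L'(y)>\eta/2$. By (13), $\mathbb EX_3\le(CR^{6-d}+o(1))\mathcal M$.

Take $R$ large and then $r$ large. With probability at least $1-\varepsilon_0$, the exploration of $\mathcal N_{j,i}$ is not stopped at $V$ vertices and
$$X\ge3\mathcal M/8,\qquad X_2\le\mathcal M/16,\qquad X_3\le\mathcal M/16.$$
On this event $S_{j+1}\cap B'$ contains at least $X-X_2-X_3\ge\mathcal M/4$ vertices whose load relative to $S_{j+1}$ is at most $\eta$. By (12), one residue class modulo $R+1$ contains at least $\kappa\sigma N\Gamma r^2=N_{j+1}$ of them. The target site is therefore good. ∎

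## 3 Proof of Theorem 3: the first-order term

### 3.1 Setting and notations

After rescaling the times we may assume $\theta_n=1$. We drop the index $n$ from $F$ and $\delta$. Since $\psi$ takes both signs, $F$ is admissible for large $n$.

For fixed $\theta>0$ and $j\in\{1,2\}$ we have $t^je^{-\theta t}\le C_\theta(e^{-\theta t/2}-e^{-\theta t})$, with $C_\theta$ locally bounded. Hence
$$\mathbb E\big[\omega_e^j\,e^{-\theta\omega_e}\big]=O(\delta).\tag{14}$$
The case $j=2$ shows that the concave function $\psi$ is $C^1$.

Similarly, $e^{-x/2}-e^{-x}\ge cx$ on $[0,1]$. For $u>0$ this gives
$$\limsup_n\ \delta^{-1}\,\mathbb E[\omega_e;\ \omega_e\le u]\le h(u):=Cu\big(\psi(1/u)-\psi(1/(2u))\big).\tag{15}$$
The assumption $\psi(\theta)=o(\theta)$ implies that $h(u)\to0$ as $u\to0$.

Write $\varphi=\sqrt\psi$ on $\{\psi>0\}$. Let $v_*$ be the maximum of $\varphi(\theta)/\theta$, and let $\theta_*$ be the smallest maximizer. Then $\varphi'(\theta_*)=v_*$.

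### 3.2 Link between the percolation model and the original model

We have $\mathbb E\,e^{-\theta T(0,y)}\le\tau_{\hat F(\theta)}(y)$ for every $y$. Under our assumptions, this inequality is asymptotically sharp.

**Lemma 9.** *If $\psi(\theta)>0$, then*
$$\sum_y\Big(\tau_{\hat F(\theta)}(y)-\mathbb E\,e^{-\theta T(0,y)}\Big)=o(1/\delta).$$

*Proof.* Use the open edges of Section 2.2. Let $\pi$ be a self-avoiding geodesic from $0$ to $y$, chosen as a function of the times. The summand is the probability that $0$ and $y$ are joined by an open self-avoiding path $\pi'$ while $\pi$ is not open.

Fix $0<u<t$. Constants $C_t$ may depend on $t$ but not on $n$ or $u$. By (4) and (P1), the function $k_t=\mathbb P(T(0,\cdot)\le t)$ satisfies $k_t\le C_tg$ and $\|k_t\|_1\le C_t/\delta$.

Suppose first that $\omega(\pi')>t$. Bound the indicator of this event by $t^{-1}\sum_{e\in\pi'}\omega_e$. By BK and (14), this case contributes at most
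$$Ct^{-1}\,\chi(\hat F(\theta))^2\,\delta\le\frac C{t\delta}.$$

Suppose now that $\omega(\pi')\le t$, and let $e$ be a closed edge of $\pi$. It lies on an excursion of $\pi$ away from $\pi'$, between two vertices $x,x'$ of $\pi'$. We obtain five disjoint paths of time at most $t$: three pieces of $\pi'$, and the two pieces of the excursion on either side of $e$. Since $\pi$ is a geodesic, the piece of $\pi'$ between $x$ and $x'$ has time at least $\omega_e$.

If $\omega_e\le u$, we use that an edge is closed with time at most $u$ with probability at most $\theta(h(u)+o(1))\delta$, by (15). The triangle $g^{*3}$ is bounded. By BK, this case contributes at most $C_t(h(u)+o(1))/\delta$.

If $u<\omega_e\le t$, the edge $e$ costs a factor $C_t\delta$. In addition, $1\le u^{-1}\sum\omega_{e'}$, where $e'$ runs over the piece of $\pi'$ between $x$ and $x'$. Marking $e'$ costs a further factor $C_t\delta/u$. By BK, and since $d>8$, this case contributes at most
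$$C_t\,\delta^{-2}\cdot\delta\cdot\frac\delta u\sum_x\langle x\rangle^{8-2d}\le\frac{C_t}u.$$

Multiply by $\delta$. Let $n\to\infty$, then $u\to0$, and finally $t\to\infty$. ∎

### 3.3 Proof of Theorem 3

Pointwise convergence of norms on $\mathbb Z^d$ implies uniform convergence on the unit sphere. So we fix $z\in\mathbb Z^d\setminus\{0\}$.

By (4) and (1), $\mu_F(z)\ge m(q)|z|_q/\theta_*$ with $q=\hat F(\theta_*)$. By (2), this is $(1+o(1))Av_*|z|\sqrt\delta$, which is the required lower bound.

For the upper bound, fix a small $\varepsilon>0$ and set $F^\flat=(1-\varepsilon\delta)F$ on $[0,\infty)$. The base laws satisfy the assumptions of the theorem with $\psi+\varepsilon p_c$ in place of $\psi$. From now on, $\varphi$, $\theta_*$, $v_*$ and the open edges refer to the base laws. The new value of $v_*$ tends to the original one as $\varepsilon\to0$.By the $C^1$ property and the minimality of $\theta_*$, we can choose $\theta'<\theta''<\theta_*$ with
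$$\varphi(\theta')>0,\qquad\frac{\varphi(\theta'')-\varphi(\theta')}{\theta''-\theta'}<(1+\varepsilon)v_*,\qquad\varphi(\theta'')<v_*\theta''.\tag{16}$$

Take $\mathbf f_1=4\ell z$, where $\ell$ is a large integer, and $\mathbf f_2=4e_i$ with $e_i$ not parallel to $z$. For $M\ge1$, put
$$r=\lfloor M/\sqrt\delta\rfloor,\qquad L=AM|\mathbf f_1|,\qquad t_*=(1+\varepsilon)v_*L,\qquad t_0=1.$$
The parameters are chosen in the order $\varepsilon$, $\ell$, $H$, then $R$ and $\kappa$, then $M$, then $D$. Finally $n\to\infty$.

*Item 1.* We have $F^\flat([0,1])\ge\hat F^\flat(\theta)-e^{-\theta}$, and $\hat F^\flat(\theta)\to p_c$ for every $\theta$. Hence $F([0,1])\ge F^\flat([0,1])\ge p_c/2$ for large $n$.

*Item 2.* The bounds involving $D$ follow from (4) and (P1). A path of base time at most $2t_1$ is either open for the parameter $\theta_*$, or it contains a closed edge of base time at most $2t_1$. By BK and (15),
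$$k(x)\le Cg(x)+C''\delta\langle x\rangle^{4-d},$$
where $C$ depends only on $d$ and $C''$ does not depend on $n$. Since $\delta\rho^2\to0$, we get $k\le C_0g$ on $\Lambda_{3\rho}$, with $C_0\ge2$ depending only on $d$.

*Item 3.* Let $v\in\Lambda_{3r/2}$ and let $B'$ be a target box. Define
$$W(\theta)=\sum_{y\in B'}\mathbb E\,e^{-\theta T^\flat(v,y)},\qquad P=\sum_{y\in B'}\mathbb P(T^\flat(v,y)\le t_*).$$
All the displacements $y-v$ lie in $r\mathbf f_1+\Lambda_{7r}$. By Lemma 9, (1) and (2), for $\theta\in\{\theta',\theta'',\theta_*\}$ and $n$ large,
$$W(\theta)=r^2\exp\big(-L(\varphi(\theta)+o_\ell(1))\big).\tag{17}$$
Here $o_\ell(1)\to0$ as $\ell\to\infty$, uniformly in $M\ge1$ and $v$.

Split $W(\theta'')$ according to whether $T^\flat>t_*$, and use Hölder's inequality on the second part:
$$W(\theta'')\le e^{-(\theta''-\theta')t_*}\,W(\theta')+P^{1-\theta''/\theta_*}\,W(\theta_*)^{\theta''/\theta_*}.$$
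By (16) and (17), the first term is at most $W(\theta'')/2$ when $\ell$ is large. Therefore
$$(P/r^2)^{1-\theta''/\theta_*}\ge\tfrac12\exp\big(L(v_*\theta''-\varphi(\theta'')-o_\ell(1))\big).$$
By the last inequality in (16), we can fix $\ell$ so that $P\ge e^Mr^2$ for all $M\ge1$.

It remains to confine the paths. Let $\mathcal C$ be the open cluster of $v$ for the parameter $\theta_*$. The tree-graph bound gives $\mathbb E|\mathcal C|^2\le C\delta^{-3}$. By Lemma 4, the Cauchy–Schwarz inequality and (P1),
$$P-Z(v)\le e^{\theta_*t_*}\Big(\mathbb E|\mathcal C|^2\ \mathbb P(\mathcal C\not\subset\Lambda_{Hr})\Big)^{1/2}\le C\delta^{-1}\exp\big(\theta_*t_*-c(H-2)M\big),$$
where $c$ and $C$ do not depend on $H$, $M$ or $n$. Since $t_*$ is proportional to $M$, we can fix $H$, independently of $M$, so that the right side is at most $r^2/2$. Then $Z(v)\ge P/2$, and Item 3 holds with $\Gamma=e^M/2$.

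*Conclusion.* Take $N_j=\lceil r^{4.1}\rceil$ and $s_j=1$ for all $j$. As $R$ and $\kappa$ do not depend on $M$, for $M$ large we have
$$\sigma_j=\frac1{\kappa\Gamma r^2}\le\frac{\varepsilon\delta p_c}2\le(F-F^\flat)([0,1]).$$
Proposition 6 gives $r\mu_F(\mathbf f_1)\le t_*+R+1$. Hence
$$\limsup_{n\to\infty}\frac{\mu_F(z)}{|z|\sqrt\delta}\le(1+\varepsilon)Av_*+\frac{R+1}{M|\mathbf f_1|}.$$
Let $M\to\infty$ and then $\varepsilon\to0$. ∎

## Appendix A. Proof of two standard lemmas

### A.1 Proof of Lemma 5

Let $1\le l\le N$. An open self-avoiding path with $N$ edges from $0$ provides $\binom Nl$ distinct sequences $(x_1,\dots,x_l)$ for which the connections $0\leftrightarrow x_1,\ \dots,\ x_{l-1}\leftrightarrow x_l$ occur disjointly. By BK, the expected number of such sequences is at most $\chi(p)^l$. The probability in question is thus at most
$$\chi(p)^l\Big/\binom Nl\le\Big(\frac{\chi(p)\,l}N\Big)^l.$$
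Take $l=\lfloor N/(e\chi(p))\rfloor$; there is nothing to prove if this is $0$. ∎

### A.2 Proof of Lemma 7

By (P2), at $p_c$ the points $v$ and $y$ are connected in $v+\Lambda_{14r}$ with probability at least $cr^{2-d}$. By BK, the length of a shortest such connection has expectation, on this event, at most $\tau_{p_c}^{*2}(y-v)\le Cr^{4-d}$. So with probability at least $cr^{2-d}/2$, there is such a connection with at most $C'r^2$ edges, where $C'$ depends only on $d$.

The edges with finite base time can be obtained by deleting each $p_c$-open edge with probability at most $2\delta/p_c$. Since $\delta r^2\le1$, the connection survives with probability bounded below.

Given the set of edges with finite base time, their times are i.i.d. with mean at most $2K\delta/p_c$. A selected connection with at most $C'r^2$ edges thus has mean time at most $2C'K/p_c$. Markov's inequality concludes the proof. ∎

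## References

1. M. Aizenman, C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).
2. R. Arratia, S. Garibaldi, A. W. Hales. The van den Berg–Kesten–Reimer operator and inequality for infinite spaces. *Bernoulli* 24 (2018).
3. A. Auffinger, M. Damron, J. Hanson. *50 Years of First-Passage Percolation.* AMS, 2017.
4. A. Auffinger, S. Tang. On the time constant of high dimensional first passage percolation. *Electron. J. Probab.* 21 (2016).
5. A.-L. Basdevant, J.-B. Gouéré, M. Théret. First-order behavior of the time constant in Bernoulli first-passage percolation. arXiv:2106.12266.
6. J. Baslingker, D. Spivak, B. Virág. The shape function of last passage percolation up to constants. arXiv:2611.24319.
7. J. van den Berg, H. Kesten. Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22 (1985).
8. J. D. Biggins. The first- and last-birth problems for a multitype age-dependent branching process. *Adv. Appl. Probab.* 8 (1976).
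9. R. Cerf, M. Théret. Weak shape theorem for first passage percolation with infinite passage times. *Ann. Inst. H. Poincaré Probab. Stat.* 52 (2016).
10. S. Chatterjee, J. Hanson. Restricted percolation critical exponents in high dimensions. *Comm. Pure Appl. Math.* 73 (2020); arXiv:1810.03750.
11. J. T. Chayes, L. Chayes, R. Durrett. Critical behavior of the two-dimensional first passage time. *J. Stat. Phys.* 45 (1986).
12. R. Fitzner, R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017). (This is the source of the range $d\ge11$ in [10] and [18].)
13. R. Durrett. Oriented percolation in two dimensions. *Ann. Probab.* 12 (1984).
14. G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).
15. C. Gu, T. Hutchcroft, X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.
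16. J. M. Hammersley, D. J. A. Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In *Bernoulli, Bayes, Laplace Anniversary Volume*, Springer, 1965.
17. T. Hara. Mean-field critical behaviour for correlation length for percolation in high dimensions. *Probab. Theory Related Fields* 86 (1990).
18. T. Hutchcroft, E. Michta, G. Slade. High-dimensional near-critical percolation and the torus plateau. *Ann. Probab.* 51 (2023); arXiv:2107.12971.
19. H. Kesten. Aspects of first passage percolation. *Lecture Notes in Math.* 1180, Springer, 1986.
20. T. M. Liggett, R. H. Schonmann, A. M. Stacey. Domination by product measures. *Ann. Probab.* 25 (1997).
21. Y. Liu, G. Slade. Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545.
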